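\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\mL}{\mathcal L}
\newcommand{\mF}{\mathcal F}
\newcommand{\mN}{\mathcal N}
\newcommand{\mX}{\mathcal X}
\newcommand{\mY}{\mathcal Y}
\newcommand{\mS}{\mathcal S}
\newcommand{\mP}{\mathcal P}
\newcommand{\mA}{\mathcal A}
\newcommand{\mQ}{\mathcal Q}
\newcommand{\mO}{\mathcal O}
\newcommand{\jn}{\langle n\rangle}
\newcommand{\tu}{\tilde u}
\newcommand{\tF}{\tilde F}
\newcommand{\uin}{u^{\mathrm{in}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Ai}{Ai}

\begin{document}

\title[Stability threshold of Hagen-Poiseuille flows]{Nonlinear stability of Hagen-Poiseuille flows in a pipe with the optimal threshold exponent}
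\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that at large Reynolds number the Hagen-Poiseuille flow in a periodic pipe with no-slip wall is asymptotically stable under all three dimensional perturbations of size $Re^{-\gamma}$ in a fixed Sobolev space, for every $\gamma>1$. No symmetry is assumed. Perturbations of size $Re^{-1}$ can grow to order one, so the stability threshold exponent of pipe flow is exactly $1$. The main step is a resolvent estimate in Sobolev spaces whose order depends on the sign of the radial frequency. It bounds every term of the linearized system in the same norm as the force, and hence survives small changes of coordinates. It also shows that Poiseuille flows in all nearly circular periodic pipes are linearly stable at large Reynolds number.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

A basic question of hydrodynamic stability, going back to the experiments of Reynolds, is how large a disturbance the laminar flow in a pipe can withstand. Let $B\subset\mathbb R^2$ be the unit disc and $\Omega=B\times(\mathbb R/L\mathbb Z)$, where $L>0$ is arbitrary but fixed. The Hagen-Poiseuille flow $Ue_z$, with $U=1-r^2$, solves the Navier-Stokes system with viscosity $\nu=Re^{-1}$ and a constant pressure gradient. A perturbation $u=(u^h,u^z)\in\mathbb R^2\times\mathbb R$ satisfies
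\begin{equation}\label{NS}
\left\{\begin{aligned}
&\partial_tu+U\partial_zu+(u^h\cdot\nabla U)e_z-\nu\Delta u+u\cdot\nabla u+\nabla p=0,\quad \dv u=0\quad\text{in }\Omega,\\
&u=0\quad\text{on }\partial\Omega,\qquad u(0)=\uin .
\end{aligned}\right.
\end{equation}
The threshold problem, posed in \cite{TTRD} and formulated mathematically in \cite{BGM}, asks for the infimum of the exponents $\gamma$ such that perturbations of size $\nu^\gamma$ stay small and decay. For pipe flow, experiments and computations have given values between $1$ and $3/2$, see the discussion in \cite{CWZ1}. Hof, Juel and Mullin \cite{HJM} measured the value $1$.

For three dimensional Couette flow, Bedrossian, Germain and Masmoudi obtained the exponent $1$ in Gevrey classes and $3/2$ in Sobolev spaces \cite{BGM2,BGM}. The exponent $1$ in Sobolev spaces is due to Wei and Zhang \cite{WZ}, and to Chen, Wei and Zhang \cite{CWZ2} in the presence of walls. For plane Poiseuille flow, the exponent $7/4$ was proved in \cite{CDLZ}, while $3/2$ is predicted in \cite{Ch}.

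Less is known for the pipe. Wang and Xie \cite{WX} proved structural stability, uniformly in the flux, for steady axisymmetric perturbations. A rigidity theorem in that class was obtained in \cite{SWX}. Chen, Wei and Zhang \cite{CWZ1} proved spectral stability in $\Omega$ for small $\nu$ without symmetry. They single out the threshold for the pipe as an open problem in \cite{CWZ1,CWZ2}, and we know of no quantitative threshold for \eqref{NS} in the literature.

The difficulty is the lift-up effect \cite{EP}. A perturbation of size $\delta\nu$ turns $U$ into a non-radial profile, called a streak, at distance $\delta$ from $U$. Since the resolvent of the linearized operator grows like a power of $Re$, this change cannot be treated as a perturbation in the usual norms. Our first result says that linear stability nevertheless persists under distortions whose size does not depend on $\nu$.

\begin{theorem}\label{thm1}
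There exist $\delta_0,\nu_0,c>0$, depending only on $L$, with the following property. Let $\Sigma=\Xi(B)$ with $\|\Xi-\mathrm{id}\|_{C^{30}(\bar B)}\le\delta_0$, and let $-\Delta V=4$ in $\Sigma$, $V=0$ on $\partial\Sigma$. If $\nu\le\nu_0$, then every eigenvalue $\lambda$ of the Navier-Stokes system linearized around $Ve_z$, with no-slip condition and axial wave number $k\in\frac{2\pi}{L}\mathbb Z$, satisfies
\[
\Re\lambda\le-c\big(\nu+\sqrt{\nu|k|}\big).
\]
\end{theorem}

The main result of the paper determines the threshold exponent. Write $u_{\ne}$ for $u$ minus its average in $z$.

\begin{theorem}\label{thm2}
{\rm(i)} For every $\beta>0$ there exist $\nu_0,c>0$, depending only on $\beta$ and $L$, such that the following holds for $\nu\le\nu_0$. If $\uin\in H^{30}(\Omega)\cap H^1_0(\Omega)$ is divergence free and
\[
\varepsilon:=\|\uin\|_{H^{30}(\Omega)}\le\nu^{1+\beta},
\]
then the strong solution of \eqref{NS} is global, and for all $t\ge0$,
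\begin{gather}
\|u(t)\|_{H^1}+e^{c\nu t}\|u(t)\|_{L^2}\le\nu^{-1-\beta/2}\varepsilon\le\nu^{\beta/2},\label{main1}\\
\|u_{\ne}(t)\|_{L^2}\le\nu^{-\beta/2}\varepsilon\,e^{-c\sqrt\nu\,t}.\label{main2}
\end{gather}

{\rm(ii)} There exist a divergence free $g\in C_c^\infty(\Omega)$ with $\|g\|_{H^{30}}\le1$ and $c_1>0$ such that, for every $\nu>0$, the solution with $\uin=\nu g$ satisfies $\sup_t\|u(t)\|_{L^2}\ge c_1$.
\end{theorem}

We add two remarks on Theorem \ref{thm2}.

\begin{remark}
In the normalization of \cite{WX}, with unit viscosity and flux $\Phi=\pi/(2\nu)$, the basin of attraction contains a ball of radius $\Phi^{-\beta}$ for every $\beta>0$ and all large $\Phi$. Up to this loss, Theorem \ref{thm2} is a time dependent and fully three dimensional counterpart of the flux independent stability found there.
\end{remark}

\begin{remark}
Part {\rm(ii)} is the classical lift-up mechanism. It gives a departure of order one, and does not assert turbulence. We do not decide whether all data of size $c\nu$ eventually decay, and we do not treat the infinite pipe. The index $30$ has not been optimized.
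\end{remark}

The proof rests on three observations. First, a change of coordinates turns the streak back into the paraboloid, at the price of small relative errors in the viscous and pressure terms. To absorb them one needs a norm in which the force controls these terms with essentially no loss in $\nu$. This fails in $L^2$. But the shear moves radial frequencies in one direction only, and the estimate becomes true if the force has more than $3/2$ derivatives on the incoming side and fewer than $1/2$ on the outgoing side. Second, in this norm the local estimate reduces to a first order ODE in the frequency variable. The global estimate then follows by compactness from Liouville theorems for a short list of limit problems. This treats the critical layer, the wall and the axis together, and no boundary layer profile has to be constructed. Third, the resulting space-time norms control $u^r$ and the angular derivative of $u^h$ at the energy level, which is what the nonlinear term requires.

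Several ingredients come from earlier work. The variables of Section \ref{sec-form} go back to \cite{BD}, and the cancellation \eqref{CWZ} is due to Chen, Wei and Zhang \cite{CWZ1}. At the wall we use a lemma of Romanov \cite{Ro}. Coordinates adapted to the streak, the splitting of the mean flow, and the null structure of the nonlinearity were used for Couette flow in \cite{BGM2,WZ,CWZ2}. Spaces of variable order are a tool of microlocal scattering theory \cite{Va}. See \cite{DZ} for related estimates for internal waves, and \cite{JW} for a complex deformation approach to the Orr-Sommerfeld equation. Compactness proofs of resolvent bounds for the Rayleigh equation appear in \cite{WZZ}.

The rest of the paper is arranged as follows. Section \ref{sec-loc} contains the formulation and the local estimates, and Section \ref{sec-unif} the uniform resolvent estimate. The linearized problem around streaks is studied in Section \ref{sec-streak}, where Theorem \ref{thm1} is proved. Theorem \ref{thm2} is proved in Section \ref{sec-non}. Elementary lemmas and the regularity of the streak are left to two appendices.

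Throughout, $a\in(0,\frac14]$ is a fixed parameter and $\jn=1+|n|$. The constants in $\lesssim$ and $\approx$ depend only on $a$ and $L$. We write
\[
f\lessapprox g\qquad\text{if}\qquad f\lesssim\nu^{-Ma}g\quad\text{for an absolute constant }M .
\]
In particular $\log(1/\nu)\lessapprox1$. An unlabelled norm is an $L^2$ norm.

\section{Stream function formulation and local a priori estimates}\label{sec-loc}

Let $k\ge2\pi/L$, $\nabla_k=(\nabla,ik)$, $\Delta_k=\Delta-k^2$ and $q=\lambda+ikU$. Negative $k$ are treated by conjugation. In this section and the next we study $H^2$ solutions of
\begin{equation}\label{res}
qu-\nu\Delta_ku+(u^h\cdot\nabla U)e_z+\nabla_kp=F,\quad\nabla_k\cdot u=0\quad\text{in }B,\qquad u=0\quad\text{on }\partial B,
\end{equation}
whose cylindrical components are functions of $r$ times $e^{in\theta}$.

\subsection{Stream function formulation}\label{sec-form}
Put $m=n^2+k^2r^2$ and
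\begin{gather*}
\mL g=\frac mr\Big(\frac rm g'\Big)'-\frac m{r^2}g,\qquad
\Gamma[F]=\frac{kr^2}m(krF^\theta-nF^z),\\
Z[F]=-i\frac mr\Big(\frac rm(nF^\theta+krF^z)\Big)'-\frac mrF^r .
\end{gather*}
Both $Z[\cdot]$ and $\Gamma[\cdot]$ annihilate gradients. A divergence free field is determined by $\psi=ru^r$ and $\Gamma=\Gamma[u]$, since
\begin{equation}\label{recover}
u^\theta=\frac{in}m\psi'+\frac\Gamma r,\qquad u^z=\frac{ikr}m\psi'-\frac n{kr^2}\Gamma .
\end{equation}
Direct computation gives
\[
Z:=Z[u]=\mL\psi,\qquad W:=r(\Delta_ku)^r=Z-\frac{2in}{r^2}\Gamma ,
\]
and shows that $\curl u$ corresponds to the pair $\big(-\frac{im}{kr^2}\Gamma,-\frac{ikr^2}mW\big)$. Using this rule twice for $\Delta_k=-\curl\curl$, one obtains from \eqref{res}
\begin{equation}\label{OS}
\left\{\begin{aligned}
&qZ+\frac{4ikn^2}m\psi-\nu\mL W=Z[F],\\
&q\Gamma+\frac{2knr^2}m\psi-\nu\Big(\frac{r^2}m\mL\frac{m\Gamma}{r^2}-\frac{2ink^2r^2}{m^2}W\Big)=\Gamma[F],
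\end{aligned}\right.
\end{equation}
with $\psi=\psi'=\Gamma=0$ at $r=1$.

\subsection{The local norms}
The viscous length is $\ell=(\nu/k)^{1/4}$ at the axis and $(\nu/k)^{1/3}$ at the wall. Set
\[
\rho=(r^2+\ell^2)^{1/2},\qquad d(r)=\rho\,\big(1-r+(\nu/k)^{1/3}\big).
\]
Cover $[0,1]$ by relatively open intervals $I_0\ni0,\ I_1,\dots,\ I_J\ni1$ which shrink dyadically towards both ends. More precisely, the length $d_j$ of $I_j$ satisfies $d_j\approx d(r)$ on $I_j$, only consecutive intervals meet, their overlap has length $\approx d_j$, and $\operatorname{dist}(I_j,\{0,1\})\approx d_j$ for $0<j<J$. Thus $J\lesssim\log(k/\nu)$. Let $r_j$ be the midpoint of $I_j$, and let $\{\chi_j\}$ be a subordinate partition of unity which is smooth on the scale $d_j$. Define
\[
\sigma_j=kr_jd_j,\qquad\epsilon_j^3=\frac\nu{\sigma_jd_j^2},\qquad\kappa_j=k+\frac\jn{r_j},\qquad K_j=1+\kappa_jd_j .
\]
On $I_j$ we use the variable $\xi=(r_j^2-r^2)/(r_jd_j)$. Then $q=\sigma_j(\zeta_j+i\xi)$ for a constant $\zeta_j$, and we put $Q_j=\sigma_j(1+|\zeta_j|)$. Each of $\sigma_j,\epsilon_j,\kappa_j,K_j,Q_j$ is comparable for consecutive $j$, and
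\begin{equation}\label{eps}
\epsilon_j\lesssim1,\qquad\epsilon_0\approx\epsilon_J\approx1,\qquad\sigma_j\epsilon_j=\nu^{1/3}(kr_j)^{2/3}\gtrsim\sqrt{\nu k}.
\end{equation}

For $0<j<J$, let $\hat g(\eta)=\int e^{-i\xi\eta}g\,d\xi$, and introduce the Fourier multipliers
\begin{equation}\label{mu}
\Lambda=K_j+|\eta|,\quad\varpi=\max\{\Lambda^{-1},\epsilon_j^3\Lambda^2\},\quad
\mu=\Big(\frac{\min\{\epsilon_j\Lambda,1\}}{\min\{\epsilon_jK_j,1\}}\Big)^{1\pm(\frac12+a)}\ \text{ for }\pm\eta\ge0 .
\end{equation}
Note that $\mu\ge1$ and $\varpi\ge\epsilon_j$. Set
\[
\|g\|_j=(r_jd_j)^{1/2}\|\mu(\chi_jg)\|_{L^2(d\xi)},\qquad\|g\|_j^+=(r_jd_j)^{1/2}\|\mu\varpi(\chi_jg)\|_{L^2(d\xi)} .
\]
For $j\in\{0,J\}$, set instead
\[
\|g\|_j=\|\chi_jg\|_{L^2(B)},\qquad\|g\|_j^+=\sum_{l=0}^2K_j^{2-l}d_j^l\|\nabla^l(\chi_jg)\|_{L^2(B)} .
\]
Let $\mathbf v_0=(\kappa_0u^h,ku^z)$ and $\mathbf v_j=(K_jd_j^{-1}u^r,\kappa_ju^\theta,ku^z)$ for $j\ge1$. The force and the solution are measured by
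\[
[F]_j=\kappa_j\|F^h\|_j+k\|F^z\|_j,\qquad N_j=\|q\mathbf v_j\|_j+\sigma_j\|\mathbf v_j\|_j^++[\nabla_kp]_j .
\]
A star, as in $N_j^*$, denotes the sum over $j$ and its neighbours. We also need the weak norm
\[
R_j=Q_j(r_jd_j)^{1/2}\|\mathbf v_j\|_{H^{-2}(I_j)},
\]
computed after rescaling $I_j$ to unit size. Here $I_0$ is regarded as a disc.

\subsection{Local a priori estimates}

\begin{lemma}\label{lemloc}
There is $c>0$ such that, if $\Re\lambda\ge-c\sqrt{\nu k}$, then for every $\vartheta>0$ and every $j$,
\begin{equation}\label{loc}
N_j\le C_\vartheta[F]_j^*+\vartheta N_j^*+C_\vartheta\mathbf 1_{\{K_j\le C_\vartheta\}}R_j ,
\end{equation}
where $C_\vartheta$ depends only on $\vartheta$ and $a$.
\end{lemma}

\begin{proof}
We drop the index $j$, except in $r_j$. By \eqref{eps}, $\Re\zeta\ge-Cc\epsilon$.

\emph{Step 1. The case $0<j<J$.} Put $G=\kappa d\,\Gamma$. By \eqref{recover}, $r_jd\,\mathbf v$ is obtained from $(K\psi,\partial_\xi\psi,G)$ by a matrix which, together with its inverse, has bounded $\xi$-derivatives of all orders. Define
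\begin{equation}\label{triple}
\tn g_l=\|\mu\Lambda^l((\zeta+i\xi)g)\|+\|\mu\Lambda^l\varpi g\| .
\end{equation}
Since $\Lambda\varpi\ge1$, one has $\tn g_{l+1}\approx K\tn g_l+\tn{\partial_\xi g}_l$. By Lemma \ref{lemA1}, multiplication by functions in $C_c^\infty$ is bounded for these norms. Choose $\bar\chi\in C_c^\infty(I_j)$ equal to one near the support of $\chi$, and let
\[
\mathsf R=\tn{\bar\chi\psi}_0+\tn{\bar\chi G}_{-1}.
\]

The operators $-d^2\mL$ and $-d^2\frac{r^2}m\mL\frac m{r^2}$ both differ from
\[
\mathsf H=-\mathsf a\partial_\xi^2+\mathsf b,\qquad\mathsf a=4r^2/r_j^2\approx1,\qquad\mathsf b=1+d^2m/r^2\approx K^2,
\]
by first order operators with bounded smooth coefficients. Moreover $d^2W=d^2\mL\psi-\frac{2ind}{\kappa r^2}G$. Multiply the two equations in \eqref{OS} by $-d^2/\sigma$ and $\kappa d/\sigma$. The coupling coefficients are then constant multiples of
\begin{equation}\label{coef}
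\frac{n^2d}{mr_j},\quad\frac{nd}{\kappa r^2},\quad\frac{nk^2r^2\kappa d}{m^2},\qquad\text{and}\qquad e=\frac{2n\kappa r^2}{mr_j}.
\end{equation}
The first three are $O(d/r_j)$ and the last is $O(1)$, together with their $\xi$-derivatives. Hence, for any cut-off $\chi'$ supported in $\{\bar\chi=1\}$, and with $P=\zeta+i\xi+\epsilon^3\mathsf H$,
\begin{equation}\label{scaled}
\begin{gathered}
P\mathsf H(\chi'\psi)=f_1,\qquad P(\chi'G)+e\chi'\psi=f_2,\\
\|\mu\Lambda^{-1}f_1\|+\|\mu f_2\|\le C_{\chi'}\big((r_jd)^{1/2}\sigma^{-1}[F]^*+\mathsf R\big).
\end{gathered}
\end{equation}

Let $H_0$ be $\mathsf H$ with coefficients frozen at a point of $\operatorname{supp}\chi'$. Lemma \ref{lemA2} gives
\begin{equation}\label{model}
\tn g_1\lesssim\|\mu\Lambda^{-1}(\zeta+i\xi+\epsilon^3H_0)H_0g\|,\qquad\tn g_0\lesssim\|\mu(\zeta+i\xi+\epsilon^3H_0)g\| .
\end{equation}
If $\operatorname{supp}\chi'$ has length $h$, Lemma \ref{lemA1} bounds the errors made by freezing the coefficients in \eqref{scaled} by $Ch\tn{\chi'\psi}_1+C_{\chi'}\mathsf R$ and $Ch\tn{\chi'G}_0+C_{\chi'}\mathsf R$. Fix $h$ small. Estimate first $\chi'\psi$, and then $\chi'G$ using $\|\mu(e\chi'\psi)\|\lesssim\tn{\chi'\psi}_1$. Write $\chi$ as a finite sum of such $\chi'$, and read off the pressure from \eqref{res}. This yields
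\[
N\lesssim[F]^*+\sigma(r_jd)^{-1/2}\mathsf R .
\]
The same quantity with one more derivative is controlled:
\[
\sigma(r_jd)^{-1/2}\big(\tn{\bar\chi\psi}_1+\tn{\bar\chi G}_0\big)\lesssim N^* .
\]
So the frequencies with $\Lambda\ge C/\vartheta$ contribute at most $\vartheta N^*$. The other frequencies occur only if $K\le C/\vartheta$, and they contribute at most $C_\vartheta R$.

\emph{Step 2. The case $j=J$.} Now $\epsilon\approx1$ and $i\xi$ is a lower order term. Let $\|\cdot\|_{(l)}$ be the $H^l$ norm on the half line in which $K$ counts as a derivative, and replace \eqref{triple} by $|\zeta|\|g\|_{(l)}+\|g\|_{(l+2)}$. Step 1 applies once we have the analogue of \eqref{model}, for which we may scale $K$ to $1$. Suppose that $(\zeta+\epsilon^3H_0)H_0g=f$, with $g=g'=0$ at the endpoint. Testing with $g$ gives
\[
(1+|\zeta|)\|g\|_{H^1}+\|g\|_{H^2}\lesssim\|f\|_{H^{-1}} .
\]
The equation then bounds $g''''$ in $H^{-1}$, and hence $g$ in $H^3$. The second estimate in \eqref{model} becomes the usual resolvent estimate for the Dirichlet problem. The frequency splitting at the end of Step 1 is replaced by interpolation.

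\emph{Step 3. The case $j=0$.} Rescale $x$ by $\ell$, and put $k'=k\ell$ and $\mathsf w=k'u^z$. Then $K\approx k'+\jn$, and $\mathbf v$ is comparable to $\ell^{-1}(Ku^h,\mathsf w)$. After multiplying $p$ and the components of $F$ by constants, \eqref{res} reads
\begin{equation}\label{axis}
(\zeta'-i|x|^2-\Delta+k'^2)(u^h,\mathsf w)+(\nabla p,\ ik'^2p-2x\cdot u^h)=(f,g),\qquad\dv u^h+i\mathsf w=0,
\end{equation}
with $\Re\zeta'\ge-c$. In these units $[F]$ becomes $K\|\chi f\|+\|\chi g\|$. Taking the divergence gives
\begin{equation}\label{axisp}
(\Delta-k'^2)p=\dv f+ig+4ix\cdot u^h .
\end{equation}
Let $p_0$ be the mean of $p$ over $I_0$ if $n=0$ and $k'\le1$, and let $p_0=0$ otherwise. Poincar\'e's inequality, in the angle if $n\ne0$, shows that
\[
K\|p-p_0\|\lesssim\|\nabla p\|+k'\|p-p_0\|,\qquad K^2\|p-p_0\|\lesssim K\|\nabla p\|+k'^2\|p\| .
\]
The first inequality also holds for $\chi(p-p_0)$. Testing \eqref{axisp} with $\chi^2(p-p_0)$ therefore gives
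\[
K\|\chi\nabla p\|+k'^2\|\chi p\|\lesssim K\|f\|+\|g\|+\|u^h\|+K\|p-p_0\|+k'^2|p_0| .
\]
Next apply the $H^2$ estimate for $\zeta'+k'^2-\Delta$ to $\chi(Ku^h,\mathsf w)$. In the rescaled units one obtains
\[
N\lesssim[F]^*+\|(Ku^h,\mathsf w)\|_{H^1(I_0)}+K\|p-p_0\|+k'^2|p_0| .
\]
For large $K$ one has $p_0=0$, and the error terms are $\lesssim K^{-1}N^*$. For bounded $K$, interpolation bounds them by $\vartheta N^*+C_\vartheta R+C_\vartheta\|(\nabla p,k'^2p)\|_{H^{-4}}$. By \eqref{axis}, the last norm is at most $C_\vartheta([F]^*+R)$. This proves the lemma.
\end{proof}

\section{Uniform estimate independent of the viscosity}\label{sec-unif}

In this section we remove the last two terms of \eqref{loc}.

\subsection{Liouville theorems for the limit problems}
Let $\Re\zeta\ge0$ and $k_*,\nu_*\ge0$. Assume that either $\gamma_*=1$, or $\gamma_*=\nu_*=0$ and $\zeta\ne0$. The \emph{radial problem} is posed on $I=(0,1)$ or $I=(0,\infty)$. Here $m$, $\mL$, $Z$, $W$ are defined as before with $k_*$ in place of $k$, $q=\zeta-i\gamma_*r^2$, and
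\begin{equation}\label{radial}
qZ+\frac{4i\gamma_*n^2}m\psi=\nu_*\mL W,\qquad
q\Gamma+\frac{2\gamma_*nr^2}m\psi=\nu_*\Big(\frac{r^2}m\mL\frac{m\Gamma}{r^2}-\frac{2ink_*^2r^2}{m^2}W\Big).
\end{equation}
If $n=0$, the terms with a factor $n$ are absent and both differential operators equal $r\partial_rr^{-1}\partial_r-k_*^2$, also when $k_*=0$. The \emph{flat problem} is posed for $y\in I=(0,\infty)$. Here $q=\zeta+i\gamma_*y$, $\mL=\partial_y^2-k_*^2$, $Z=\mL\psi$, and
\begin{equation}\label{flat}
(q-\nu_*\mL)Z=0,\qquad(q-\nu_*\mL)\Gamma+e_*\psi=0,
\end{equation}
with a constant $e_*$. We consider distributional solutions with the following properties.
\begin{enumerate}
\item[(C1)] $\psi\in L^2_{loc}(I)$. Near each finite endpoint $\int|\psi|^2y^{-1}dy<\infty$, where $y$ is the distance to that endpoint. If $I$ is unbounded, then $\int^\infty|\psi(y)|^2y^{-3}dy<\infty$.
\item[(C2)] If $\gamma_*=1$ and $\nu_*=0$, then $\int_0^\infty\eta^{1+2a}|\widehat{\chi g}|^2d\eta<\infty$ for $g=\psi,\psi',\Gamma$ and all $\chi\in C_c^\infty(I)$. The Fourier transform is taken in $\xi=-r^2$ or in $\xi=y$.
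\item[(C3)] If $\nu_*>0$, then $I=(0,\infty)$. The local $H^2$ norms of $\psi,\psi',\Gamma$ grow at most polynomially, and they decay faster than any power if $k_*>0$. In the flat problem, $\psi=\psi'=\Gamma=0$ at $0$. In the radial problem, $e^{in\theta}(\psi,Z,W,\Gamma)$ is smooth at the origin, and $\psi,W,\Gamma$ vanish there.
\end{enumerate}

\begin{lemma}\label{lemLiou}
Every solution of \eqref{radial} or \eqref{flat} satisfying {\rm(C1)--(C3)} is zero.
\end{lemma}

\begin{proof}
First note that $Z=0$ implies $\psi=0$. Indeed, by (C1) at $0$, $\psi$ is then a multiple of $rI_n'(k_*r)$ (with $I_n$ the modified Bessel function), $r^{|n|}$, $r^2$, $\sinh k_*y$ or $y$, according to the case. Each of these violates (C1) at the other end. This settles the case $\gamma_*=0$, so let $\gamma_*=1$.

\emph{Step 1. The case $\nu_*=0$.} By (C2), the positive frequencies of $\chi Z$ and $\chi\Gamma$ belong to $H^{-1/2+a}$, which is false for a Dirac mass. Hence $qZ=0$ implies $Z=0$, and $q\Gamma=0$ implies $\Gamma=0$. It remains to prove $\psi=0$ in the radial problem with $n\ne0$. With $c_*=-i\zeta$, the equation is
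\begin{equation}\label{Ray}
(r^2-c_*)\mL\psi=\frac{4n^2}m\psi .
\end{equation}
The indicial roots at $r=0$ are $\pm|n|$, or $\pm\sqrt{n^2+4}$ if $c_*=0$. At infinity the solutions behave like $r^{\pm\sqrt{n^2+4}}$ if $k_*=0$, and exponentially if $k_*>0$. Condition (C1) selects the decaying solution at each of these ends. If $I=(0,1)$, it makes $\psi$ analytic at $r=1$ with $\psi(1)=0$, even when $c_*=1$. So no boundary terms arise below. In particular $\int Z\bar\psi\frac rm\,dr$ is real, and \eqref{Ray} gives $\psi=0$ if $c_*\notin\mathbb R$.

Suppose that $c_*=r_c^2$ with $r_c\in I$. On each side of $r_c$, $\psi$ is a combination of an analytic solution vanishing at $r_c$ and a solution $1+O(|r-r_c|\,|\log|r-r_c||)$. A jump of $\psi$ would produce a Dirac mass in \eqref{Ray}, so $\psi$ is continuous and lies in $H^1_{loc}$. Thus
\[
Z=\frac{4n^2\psi}{m(r^2-c_*+i0)}+C\delta_{r_c}.
\]
The Fourier transform of $(\xi-i0)^{-1}$ is supported in $\eta\le0$. By the Riemann-Lebesgue lemma, the localized transform of the first term therefore tends to zero as $\eta\to+\infty$. Then (C2) forces $C=0$, and the imaginary part of $\int Z\bar\psi\frac rm\,dr$ gives $\psi(r_c)=0$.

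For every real $c_*$, the function $g=\psi/(r^2-c_*)$ is now smooth up to any critical point $r_c>0$ from either side, and it satisfies
\[
\Big(\frac rm(r^2-c_*)^2g'\Big)'=\frac{(r^2-c_*)^2}rg .
\]
Testing with $g$ gives $g=0$.

\emph{Step 2. The flat problem with $\nu_*>0$.} Scale $\nu_*$ to $1$. By (C3), $Z=C\Ai(e^{i\pi/6}(y+z))$, where $z=-i(\zeta+k_*^2)$ has $\Im z\le0$. Since $\psi(0)=\psi'(0)=0$, condition (C1) at infinity forces $\int_0^\infty e^{-k_*y}Z\,dy=0$. Lemma \ref{lemA3} gives $C=0$, so $\psi=0$. Then $\Gamma$ is a decaying solution of $(q-\mL)\Gamma=0$ with $\Gamma(0)=0$, and testing with $\Gamma$ gives $\Gamma=0$.

\emph{Step 3. The radial problem with $\nu_*>0$.} Write $\Delta=\partial_r^2+r^{-1}\partial_r-m/r^2$, and let $\mL^*=m^{-1}\mL m$ be the formal adjoint of $\mL$ in $L^2(r\,dr)$. One has $\mL+\mL^*=2\Delta+4k_*^2n^2/m^2$. Subtracting $2in/r^2$ times the second equation of \eqref{radial} from the first yields
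\begin{equation}\label{Weq}
qW-2\nu_*\Delta W+\nu_*\mL^*Z=0 .
\end{equation}
As in \cite{CWZ1}, test the first equation of \eqref{radial} with $Z$, test \eqref{Weq} with $W$, and add the real parts. The terms with $\mL$ and $\mL^*$ cancel, and the term with $\psi$ is purely imaginary. Provided that there are no boundary terms at infinity, this gives
\begin{equation}\label{CWZ}
\Re\zeta\int_0^\infty(|Z|^2+|W|^2)r\,dr+2\nu_*\int_0^\infty\Big(|W'|^2+\frac m{r^2}|W|^2\Big)r\,dr=0 .
\end{equation}

For $k_*>0$ the required decay is part of (C3). For $k_*=0$ and $n=0$, both $Z=W$ and $\Gamma$ are polynomially bounded solutions of $(q-\nu_*\mL)g=0$, so they have Gaussian decay. For $k_*=0$ and $n\ne0$, put $H=q-\nu_*\Delta$ and $g=Z-W$. Then $Hg=-4i\psi$ and $HW=-\nu_*\Delta g$, so that
\[
H\Delta Hg=-4i(H-\nu_*\Delta)g .
\]
This is a sixth order equation with rational coefficients. Its characteristic equation at infinity is $\varsigma^2(\nu_*\varsigma^2+ir^2)^2=0$. By the theory of irregular singular points \cite{Wa}, it has a basis of solutions of which two grow like Gaussians, two decay like Gaussians, and two behave like $r^{-2\pm\sqrt{n^2+4}}$, with differentiable expansions. Conditions (C1) and (C3) leave only $\psi=O(r^{-\sqrt5})$, with the corresponding bounds for derivatives.

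Hence \eqref{CWZ} holds, and $W=0$. Now $\psi$ is a smooth solution of the inviscid equation, so $\psi=0$ by Step 1. If $n\ne0$, then $\Gamma=0$ because $Z=W=0$. If $n=0$, test $(q-\nu_*\mL)\Gamma=0$ with $\Gamma$ in $L^2(dr/r)$.
\end{proof}

\subsection{The resolvent estimate}
Consider weights of the form
\[
\omega_j=\frac{b_j(r_jd_j)^{1/2}}{Q_j\phi_j},
\]
where the positive numbers $b_j$, and also the $\phi_j$, are comparable for consecutive $j$. We call them \emph{admissible} if $K_j^{-1}\lesssim b_j\lesssim K_j$ and
\begin{equation}\label{adm}
(d_{j'}/d_j)^a\lesssim\phi_{j'}/\phi_j\lesssim(d_{j'}/d_j)^{1-a}
\end{equation}
whenever $d_{j'}\ge d_j$ and $r_j,r_{j'}$ lie on the same side of $1/2$.

\begin{pro}\label{prores}
There are $c,\nu_0>0$ such that, for $\nu\le\nu_0$, $k\ge2\pi/L$, $n\in\mathbb Z$, $\Re\lambda\ge-c\sqrt{\nu k}$ and admissible weights, every solution of \eqref{res} satisfies
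\[
\max_j\omega_jN_j\lesssim\max_j\omega_j[F]_j .
\]
\end{pro}

\begin{proof}
Otherwise there is a sequence of solutions with $\nu\to0$, $\Re\lambda\ge-o(1)\sqrt{\nu k}$ and $\max\omega_j[F]_j=o(\max\omega_jN_j)$. We pass to subsequences freely. Let $j_*$ maximize $\omega_jN_j$. Lemma \ref{lemloc} with small $\vartheta$ gives $K_{j_*}\lesssim1$ and $R_{j_*}\gtrsim N_{j_*}$. Put $\mathsf N_j=(r_jd_j)^{1/2}N_j/Q_j$, and normalize $\mathsf N_{j_*}=\phi_{j_*}=1$. Then
\begin{equation}\label{growth}
\mathsf N_j\lesssim K_j\phi_j,\qquad(r_jd_j)^{1/2}[F]_j/Q_j=o(1)K_j\phi_j .
\end{equation}
For bounded $K_j$, the quantity $\mathsf N_j^*$ bounds $r_jd_j\mathbf v_j$ in $H^{-1}$ of the rescaled $I_j$, and hence bounds $\psi$ in $L^2(d\xi)$.

Let $d_*=d_{j_*}$. There are three possibilities.
\begin{itemize}
\item If $d_*\not\to0$, then $n$ and $k$ are bounded, and we do not rescale.
\item If $r_{j_*}\to0$, then $n$ and $kd_*$ are bounded. We use the variable $r/d_*$ and put $k_*=\lim kd_*$.
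\item If $r_{j_*}\to1$, we use $y=(1-r)/d_*$, put $k_*=\lim d_*\sqrt{n^2+k^2}$, and replace $\Gamma$ by $\kappa_{j_*}d_*\Gamma$.
\end{itemize}
By \eqref{growth}, $(\psi,\Gamma)$ converges weakly on every interval $I_j$ with $j-j_*$ fixed. The limit is nonzero, because $R_{j_*}\gtrsim N_{j_*}$ and $H^{-1}\subset H^{-2}$ is compact. Divide the equations by $Q_{j_*}$. In the first two cases the limit solves \eqref{radial}. In the third case it solves \eqref{flat}, since the first three coefficients in \eqref{coef} tend to zero. If $|\zeta_{j_*}|\to\infty$, then $\gamma_*=\nu_*=0$. Otherwise we normalize $\gamma_*=1$, and $\nu_*\approx\lim\epsilon_{j_*}^3$. By \eqref{eps}, $\Re\zeta\ge0$.

It remains to check (C1)--(C3). Suppose first that $I$ is unbounded. If $k_*=0$, the limits of the $K_j$ are uniformly bounded, so \eqref{adm} and \eqref{growth} give (C1) at infinity. If $k_*>0$, let $\bar{\mathsf N}_l$ be the limit of $\mathsf N_j$ on the $l$-th interval from $j_*$ in the direction of infinity. It grows at most geometrically. Since the limits of $K_j$ now tend to infinity with $l$, \eqref{loc} gives
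\[
\bar{\mathsf N}_l\le C\vartheta\max_{|l'-l|\le1}\bar{\mathsf N}_{l'}\qquad\text{for }l\ge l(\vartheta).
\]
Iterating this inequality $l-l(\vartheta)$ times shows that $\bar{\mathsf N}_l$ decays faster than any geometric sequence. This gives the conditions at infinity in (C1) and (C3).

Towards a finite endpoint the $K_j$ stay bounded. If the number of intervals between $I_{j_*}$ and that endpoint tends to infinity, then (C1) follows from \eqref{adm} and \eqref{growth}. If it stays bounded, then $u^h$ is bounded in $L^2$ near the axis, or $\psi$ is bounded in $H^1$ and vanishes at the wall. Again (C1) holds. When $\nu_*>0$ we are in this second situation, with $d_*\to0$, and $\mathbf v$ is bounded in $H^2$ up to the endpoint. The no-slip conditions then pass to the limit. At the axis, the limit of $(u^h,\mathsf w)$ is smooth by elliptic regularity for \eqref{axis}--\eqref{axisp}; if $k'\to0$, the limit of $k'^2p$ is a constant. This gives (C3). Finally, if $\gamma_*=1$ and $\nu_*=0$, then $\mu\varpi$ converges to a positive multiple of $\Lambda^{1/2+a}$ for $\eta>0$, and Fatou's lemma gives (C2).

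The limit contradicts Lemma \ref{lemLiou}, and the proposition is proved.
\end{proof}

\section{Analysis on the linearized problem around streaks}\label{sec-streak}

\subsection{Straightening the streak}
Let $v(t,x)\in\mathbb R^2$ and $V(t,x)$ solve, in $B$ and with zero boundary values,
\begin{equation}\label{streak}
\begin{gathered}
\partial_tv+v\cdot\nabla v-\nu\Delta v+\nabla\pi=0,\qquad\dv v=0,\\
\partial_tV+v\cdot\nabla V-\nu\Delta V=4\nu,\qquad V(0)=U .
\end{gathered}
\end{equation}
Put $\tau=\nu t$. We write $h=\mO(\delta)$ if $|(1-r)^l\nabla^l\partial_\theta^{l'}h|\lesssim\delta$ for $l+l'\le10$ and all $\tau\ge0$, and if $\partial_\tau h$ obeys the same bounds on compact subsets of $B$. The next lemma is proved in Appendix \ref{appB}.

\begin{lemma}\label{lemX}
Let $v(0)\in H^1_0$ be divergence free with $\|v(0)\|_{H^{30}}\lesssim\delta\nu$, where $\delta$ is small. Then $\nu^{-1}\|v\|_{H^2}+\|V-U\|_{C^{5/2}}\lesssim\delta$ for all $t$. There are numbers $\alpha(\tau)$ and diffeomorphisms $X(\tau,\cdot)$ of $\bar B$, with $X(0,\cdot)=\mathrm{id}$, such that $V\circ X=\alpha U$ and
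\[
\alpha-1,\quad\nabla X-\mathrm{Id},\quad\nabla^2X,\quad\partial_\tau X,\quad U\nabla^3X,\quad U\nabla\partial_\tau X\quad\text{are all }\mO(\delta).
\]
\end{lemma}

For $k\ne0$ we consider the problem
\begin{equation}\label{LV}
(\partial_t+ikV-\nu\Delta_k)u+(u^h\cdot\nabla V)e_z+\nabla_kp=F,\quad\nabla_k\cdot u=0,\quad u|_{\partial B}=0 .
\end{equation}
With $\mathsf J=\det\nabla X$, define the Piola transform of a vector field by
\[
\tu^h=\mathsf J(\nabla X)^{-1}u^h\circ X,\qquad\tu^z=\mathsf J\,u^z\circ X .
\]
It preserves the divergence free and no-slip conditions, and $\mathsf J(u\cdot\nabla f)\circ X=\tu\cdot\nabla(f\circ X)$. By Hardy's inequality it is an isomorphism of $H^2\cap H^1_0$. With the new time $s=\int_0^t\alpha\,dt'\approx t$ and $\tilde p=\alpha^{-1}p\circ X$, the system \eqref{LV} becomes
\begin{equation}\label{LU}
(\partial_s+ikU-\nu\Delta_k)\tu+(\tu^h\cdot\nabla U)e_z+\nabla_k\tilde p=\alpha^{-1}\tF+\mP(\tu,\tilde p).
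\end{equation}
The transport and lift-up terms are transformed exactly. The horizontal part of $\mP$ is a sum of coefficients $\mO(\delta)$ times components of
\begin{equation}\label{list}
\nu\nabla^2\tu^h,\quad\nu\nabla\tu^h,\quad\nu k^2\tu^h,\quad\nu\tu^h/U,\quad\nabla\tilde p .
\end{equation}
The vertical part has the same form, with $\tu^z$ in place of $\tu^h$ and $k\tilde p$ in place of $\nabla\tilde p$.

We record three properties of the norms of Section \ref{sec-loc}.
\begin{enumerate}
\item[(P1)] Each term in \eqref{list}, and each vertical counterpart, has norm $[\,\cdot\,]_j\lesssim N_j^*$. This follows from $\sigma_j\varpi\ge\nu\Lambda^2/d_j^2$, and from Hardy's inequality if $j=J$.
\item[(P2)] Replacing $n$ by $n+n'$ changes $\kappa_j$ and $K_j$ by at most a factor $\langle n'\rangle$, and $\mu$ by at most $\langle n'\rangle^2$. In particular, Cartesian and polar components may be used interchangeably.
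\item[(P3)] For radial $h$ one has $\|hg\|_j\lesssim\sum_{l\le3}\sup_{I_j}|d_j^l\partial_r^lh|\,\|g\|_j$, by Lemma \ref{lemA1}. For $j\in\{0,J\}$ only $l=0$ is needed.
\end{enumerate}
If $h=\sum h_{n'}e^{in'\theta}=\mO(\delta)$, the factor in (P3) for $h_{n'}$ is $\lesssim\delta\langle n'\rangle^{-7}$.

\begin{proof}[Proof of Theorem \ref{thm1}]
For $k=0$ the operator is triangular, with the Stokes operator and the Dirichlet Laplacian on the diagonal, so $\Re\lambda\le-c\nu$. Let $k\ne0$. By Schauder estimates, $\|V\circ\Xi-U\|_{C^{28}}\lesssim\delta_0$. Step 2 of Appendix \ref{appB}, applied to $V\circ\Xi$, gives a time independent $X:\bar B\to\bar\Sigma$ with the bounds of Lemma \ref{lemX}. An eigenfunction then solves \eqref{res} with $\lambda/\alpha$ in place of $\lambda$ and $F=\mP(\tu,\tilde p)$.

Take $a=1/4$, $b_j=1$ and $\phi_j=d_j^{1/2}$, and let $\mathsf E$ be the $\ell^2_n$ norm of $\max_j\omega_jN_j$. It is finite by elliptic regularity. If $\Re\lambda/\alpha\ge-c\sqrt{\nu|k|}$, then Proposition \ref{prores}, (P1)--(P3) and Young's inequality in $n$ give $\mathsf E\le C\delta_0\mathsf E$. Hence $\mathsf E=0$ for small $\delta_0$.
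\end{proof}

\subsection{Space-time estimates}
Recall that $\ell$ and $\rho$ depend on $|k|$. Put
\[
\partial_*=r^{-1}\partial_\theta,\qquad\kappa=|k|+\jn/\rho,\qquad\Theta=\frac{|k|\rho}{1+|k|\rho},
\]
where $\kappa$ acts as an angular Fourier multiplier on each circle. Let $\chi$ be a smooth cut-off equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Split
\[
\tu^h=u^\flat+u^\sharp e_\theta,\qquad u^\sharp=(1-\chi(r/\ell))\tu^\theta,
\]
and collect the good derivatives in
\[
Du=\big(\nabla u^\flat,\ \partial_*\tu^h,\ \tu^h/\rho,\ k\tu\big).
\]
Then
\begin{equation}\label{point}
|k|\kappa^{-1}\le\Theta,\qquad|k\tu^h|\lesssim\Theta|Du|,\qquad|\partial_*u^\sharp|\lesssim|Du| .
\end{equation}
From now on, \emph{every space-time norm of a mode $k\ne0$ contains the weight $e^{c\sqrt\nu s}$}, where $c>0$ is so small that Proposition \ref{prores} applies for $\Re\lambda\ge-c\sqrt\nu$. On a time interval $[0,T]$ define
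\begin{align*}
\mS(u)&=\|\nabla_ku\|_{L^\infty L^2}+\nu^{1/2}\|\nabla_k^2u\|_{L^2L^2},\\
\|u\|_{\mX_k}&=\|Du\|_{L^\infty L^2}+\nu^{1/6}\|\Theta^{1/2}Du\|_{L^2L^2}+\nu^{1/2}\|\nabla u\|_{L^2L^2}+\nu\mS(u),\\
\|F\|_{\mY_k}&=\|\tF^h\|_{L^2L^2}+\|k\kappa^{-1}\tF^z\|_{L^2L^2}+\nu\|F\|_{L^2L^2}.
\end{align*}

\begin{pro}\label{prolin}
Let $\delta\le\nu^\beta$ and let $a/\beta$ be sufficiently small. For small $\nu$, all $k\ne0$ and all $T$, the solution of \eqref{LV} satisfies
\begin{equation}\label{lin}
\|u\|_{\mX_k}\lessapprox|k|^4\|u(0)\|_{C^7}+\nu^{-1/2}\|F\|_{\mY_k}.
\end{equation}
\end{pro}

\begin{proof}
Let $k>0$, extend $F$ by zero beyond $T$, and call the right hand side $\mathsf D$. Testing \eqref{LV} with the Stokes operator applied to $u$ gives
\begin{equation}\label{strong}
\mS(u)\lesssim\|\nabla_ku(0)\|+\nu^{-1/2}\big(\|F\|_{L^2L^2}+\|ku\|_{L^2L^2}\big).
\end{equation}

\emph{Step 1. The weights.} For functions of $s$ vanishing for $s<0$, take the Laplace transform on a line $\Re\lambda=\lambda_0\ge-c\sqrt\nu$. Put
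\[
S_j=\sigma_j\Big(1+\frac{\min\{|\lambda+ik|,k\}}{kr_j^2}\Big),\qquad w_j=\Big(\frac{S_j}{K_j}+\frac{\nu K_j^2}{d_j^2}\Big)^{-1/2},
\]
\[
\|F\|_\mF^2=\int\sum_{n,j}w_j^2[F]_j^2\,|d\lambda|,\qquad\mN^2=\int\sum_{n,j}w_j^2N_j^2\,|d\lambda| .
\]
We claim that the solution of the unperturbed system, with force $F$ and zero initial data, satisfies
\begin{equation}\label{NF}
\mN\lessapprox\|F\|_\mF .
\end{equation}
The linearized operator has compact resolvent and generates an analytic semigroup. By Proposition \ref{prores} it has no spectrum in $\Re\lambda\ge-c\sqrt\nu$. So it suffices to prove \eqref{NF} for each $\lambda$ and $n$.

If $k>\nu^{-2}$, then $K_j\gtrsim k^{2/3}\nu^{1/3}$ is large for every $j$, and \eqref{NF} follows by summing \eqref{loc}. Let $k\le\nu^{-2}$. One has $w_j=\omega_j$ for the choice
\[
b_j=w_jS_j^{1/2},\qquad\phi_j^0=(r_jd_jS_j)^{1/2}/Q_j,
\]
and $K_j^{-1}\lesssim b_j\le K_j^{1/2}$. Moreover
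\[
\phi_j^0\approx\frac{d_j\big(kd_j^2+\min\{|\lambda+ik|,k\}\big)^{1/2}}{kd_j^2+|\lambda+ik|}\quad(r_j\le\tfrac12),\qquad
\phi_j^0\approx\frac{k^{1/2}d_j}{kd_j+|\lambda|}\quad(r_j\ge\tfrac12).
\]
On each side, up to constants, $\phi_j^0$ is nondecreasing in $d_j$ and $\phi_j^0/d_j$ is nonincreasing. Hence $\phi_j=(\phi_j^0)^{1-2a}d_j^a$ satisfies \eqref{adm}. The ratio $\phi_j/\phi_j^0$ varies with $j$ by a factor $\lessapprox1$, and $J\lessapprox1$. So \eqref{NF} follows from Proposition \ref{prores}.

\emph{Step 2. The perturbation.} We claim that multiplication by $h=\mO(\delta)$ has norm $\lesssim\delta$ on the horizontal and on the vertical components of $\mF$. A shift of $n$ by $n'$ costs at most $\langle n'\rangle^4$ by (P2), which is summable against $\langle n'\rangle^{-7}$. It remains to consider one coefficient $h_{n'}(s,r)$ for fixed $n$ and $j$. If $I_j\not\subset[0,\frac12]$, then $w_j$ is comparable to a constant in $\lambda$, and (P3) suffices. Otherwise
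\[
w_j\approx(A_1+A_2|\lambda+ik|)^{-1/2}+(A_1+A_2k)^{-1/2},\qquad A_1/A_2\ge kr_j^2\gtrsim\sqrt\nu,
\]
with $A_1,A_2$ independent of $\lambda$. The factor in (P3) for $\partial_sh_{n'}$ is $\lesssim\delta\nu\langle n'\rangle^{-7}$. By the Leibniz rule, the multiplication operator and its adjoint are bounded for the weights $1$ and $A_1+A_2|\lambda+ik|$. Interpolation and duality give the bound for $w_j$.

By (P1), it follows that $\|\mP\|_\mF\lesssim\delta\mN$. Since $\delta\le\nu^\beta$, the Neumann series for \eqref{LU} with zero initial data converges on every line. Its terms do not depend on the line. On a line far to the right its sum is the actual solution, which grows at most exponentially. Therefore \eqref{NF} holds for \eqref{LU} as well. From now on $\lambda_0=-c\sqrt\nu$.

\emph{Step 3. The data.} Apply Step 2 to $\tu-e^{-s}u(0)$. By \eqref{mu},
\[
w_j\mu\lessapprox\nu^{-1/2}d_j/K_j\le\nu^{-1/2}\kappa_j^{-1}.
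\]
Indeed, $\mu=1$ if $\epsilon_jK_j\ge1$, which is always the case for $k>\nu^{-2}$. Otherwise $w_j\mu\le(K_j/\sigma_j)^{1/2}(\epsilon_jK_j)^{-3/2-a}$. Hence $\|\alpha^{-1}\tF\|_\mF\lessapprox\mathsf D$.

The remaining forces are of the form $e^{-s}g$, possibly times a coefficient $\mO(\delta)$, where $\|g\|_{C^5}\lesssim k^2\|u(0)\|_{C^7}$. Since $\mu\le(1+|\eta|)^2$, the angular modes of $g$ satisfy
\[
w_j^2[g_n]_j^2\lesssim\frac{(k+\jn)^3\|g_n\|_{C^2}^2}{kr_j^2+\min\{|\lambda+ik|,k\}} .
\]
Integrating against $|\lambda+1|^{-2}$ and summing in $j$ cost only powers of $\log(k/\nu)$. We conclude that $\mN\lessapprox\mathsf D$.

\emph{Step 4. Return to Lebesgue norms.} With $\mathbf u=(\kappa\tu^h,k\tu^z)$, we claim that
\begin{equation}\label{out}
\|\mathbf u\|_{L^\infty L^2}+\nu^{1/6}\|(k\rho)^{1/3}\mathbf u\|_{L^2L^2}+\nu^{1/2}\|(\kappa\nabla\tu^h,k\nabla\tu^z)\|_{L^2L^2}\lessapprox\mathsf D .
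\end{equation}
This is clear for $e^{-s}u(0)$. For the difference, fix $n$ and $j$, and let $g(\lambda)$ be the transform of $\chi_j\mathbf v_j$. For $j\in\{0,J\}$ read $\mu=1$ and $\varpi=K_j^2$. Split the line into two sets according to whether $S_j\le C_1\sigma_j$, where $C_1$ is a large constant.

On the first set, $w_j\gtrsim(\sigma_j\varpi(0))^{-1/2}$. By \eqref{mu}, $\varpi(0)/\varpi\lessapprox\mu^2$. Therefore
\[
\|(\sigma_j\varpi)^{1/2}g\|+\|(\sigma_j\varpi)^{-1/2}(qg)\|+\nu^{1/2}\|\nabla g\|\lessapprox w_jN_j .
\]
Together with $\varpi\gtrsim\epsilon_j$ and \eqref{eps}, this gives the two $L^2L^2$ bounds. For the $L^\infty L^2$ bound, let $g_1(s)$ be the inverse transform of this part. Use
\[
\partial_s\|g_1\|^2=2\Re\langle(\partial_s+ikU)g_1,g_1\rangle
\]
and pair the first two norms above. The derivative of the time weight is harmless by \eqref{eps}.

On the second set, $|q|\approx|\lambda+ik|\gtrsim\sigma_j$ on $I_j$. With $Q'=|\lambda+ik|+\nu K_j^2/d_j^2$, one has
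\[
Q'\|g\|+(\nu Q')^{1/2}\|\nabla g\|\lesssim N_j,\qquad w_j^{-2}\lesssim\min\{|\lambda+ik|,k\}+\nu K_j^2/d_j^2\le Q' .
\]
The $L^2L^2$ bounds follow. The integral of $(w_jQ')^{-2}$ over this set is $\lesssim\log(1/\nu)$, because $\nu K_j^2/d_j^2\gtrsim\nu k$. The Cauchy-Schwarz inequality in $\lambda$ then gives the $L^\infty L^2$ bound. Summing the squares in $n$ and $j$ proves \eqref{out}.

\emph{Step 5. The axis.} On circles with $r\ge2\ell$ one has $u^\flat=\tu^re_r$, and the divergence free condition gives $\|Du\|_{L^2_\theta}\lesssim\|\mathbf u\|_{L^2_\theta}$. For $r\le2\ell$ we must also bound $\nabla\tu^h$. Its weighted $L^2L^2$ bound is contained in \eqref{out}, since $\Theta^{1/2}\le(k\rho)^{1/3}$ and $\nu^{1/6}(k\ell)^{1/3}=\nu^{1/2}/\ell$. For its $L^\infty L^2$ bound we use the equation
\[
(\partial_t+ikV-\nu\Delta_k)\curl u^h=\curl F^h-ik\nabla V\times u^h
\]
in the original coordinates, with the cut-off $\bar\chi=\chi(|X^{-1}|/2\ell)$. On its support $|\nabla V|\lesssim\ell$ and $|\partial_t\bar\chi|\lesssim\nu/\ell$. The energy estimate and Poincar\'e's inequality give
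\[
\|\bar\chi\curl u^h\|_{L^\infty L^2}\lesssim\|\nabla u(0)\|+\nu^{-1/2}\|F^h\|+\nu^{-1/2}k\ell^2\|u^h\|+\nu^{1/2}\ell^{-1}\|\nabla u^h\| ,
\]
where the last three norms are $L^2L^2$ norms over the support of $\bar\chi$. As $k\ell^4=\nu$, the right hand side is $\lessapprox\mathsf D$ by \eqref{out}. Since $\dv u^h=-iku^z$, it follows that $\|\nabla(\bar\chi u^h)\|_{L^\infty L^2}\lessapprox\mathsf D$.

Finally, \eqref{out} gives $\|ku\|_{L^2L^2}\lessapprox\nu^{-1/2}\mathsf D$. Hence $\nu\mS(u)\lessapprox\mathsf D$ by \eqref{strong}, and \eqref{lin} is proved.
\end{proof}

\section{Nonlinear Stability}\label{sec-non}

We now prove Theorem \ref{thm2}. Let $u$ be the local strong solution on $[0,T]$. Denote its modes with $k\ne0$ by $u_k$, and its average in $z$ by $\bar u$. Let $(v,V)$ solve \eqref{streak} with $v(0)=\bar u^h(0)$, so that Lemma \ref{lemX} applies with $\delta=\varepsilon/\nu\le\nu^\beta$. Define $V_1$ by
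\begin{equation}\label{V1}
(\partial_t+\bar u^h\cdot\nabla-\nu\Delta)V_1=-(\bar u^h-v)\cdot\nabla V,\qquad V_1(0)=0,\qquad V_1|_{\partial B}=0,
\end{equation}
and define $u_0$ by $Ue_z+\bar u=(V+V_1)e_z+u_0$. Put
\[
F_k=-\sum_{k_1+k_2=k}u_{k_1}\cdot\nabla_{k_2}u_{k_2},\qquad F_k'=-ikV_1u_k-(u_k^h\cdot\nabla V_1)e_z .
\]
For $k\ne0$, $u_k$ solves \eqref{LV} with force $F_k+F_k'$. The equation for $u_0$ has no lift-up term:
\begin{equation}\label{zero}
\partial_tu_0-\nu\Delta u_0+\nabla p_0=F_0,\qquad\dv u_0^h=0,\qquad u_0(0)=\bar u(0).
\end{equation}
For $k=0$ we set $u^\sharp=0$, $u^\flat=\tu^h$ and $Du=(\nabla\tu^h,\tu)$. We define $\mX_0$ like $\mX_k$, without the time weight and without the term containing $\Theta$. Let
\[
E=\sum_k\|u_k\|_{\mX_k}.
\]
Strong solutions propagate $z$-derivatives, so $E$ is finite and continuous in $T$. Its value at $T=0$ is $\lessapprox\varepsilon$. We assume that
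\begin{equation}\label{boot}
E\le\nu^{1+\beta/2}
\end{equation}
and improve this bound.

\subsection{The quadratic terms}
In two dimensions $\|f\|_{L^\infty}\lesssim\|f\|_{H^1}^{1-a}\|f\|_{H^2}^a$. Moreover $\|\Theta^{1/2}u^\flat\|_{H^1}\lesssim\|\Theta^{1/2}Du\|$, and the $H^2$ norms of $u^\flat$ and $\Theta^{1/2}u^\flat$ are $\lesssim\nu^{-1/2}\|\nabla_k^2u\|$. Interpolation with $\mS(u)$ therefore gives, for every mode,
\begin{equation}\label{emb}
\nu^{\frac12}\|u\|_{L^2L^\infty}+\|u^\flat\|_{L^{2/a}L^\infty}+\nu^{\frac12}\|\nabla u\|_{L^{2/(1-a)}L^2}+\nu^{\frac16}\|\Theta^{\frac12}u^\flat\|_{L^2L^\infty}\lessapprox\|u\|_{\mX_k},
\end{equation}
where the last term on the left is omitted for $k=0$.

\begin{lemma}\label{lembil}
It holds that
\[
\sum_{k\ne0}\|F_k\|_{\mY_k}\lessapprox\nu^{-1/2}E^2,\qquad\|u_0\|_{\mX_0}\lessapprox\varepsilon+\nu^{-1}E^2 .
\]
\end{lemma}

\begin{proof}
Write $u=u_{k_1}$, $u'=u_{k_2}$, $k=k_1+k_2$ and $F=u\cdot\nabla_{k_2}u'$. We omit compositions with $X$. Then
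\[
\mathsf JF=(u^\flat\cdot\nabla+u^\sharp\partial_*+ik_2\tu^z)u' ,
\]
and hence
\[
|\tF^h|+|\tF^z-\partial_*(u^\sharp u'^z)|\lesssim|u^\flat||\nabla u'|+|u||Du'|+|Du||u'| .
\]
By \eqref{emb}, the right hand side has $L^2L^2$ norm $\lessapprox\nu^{-1/2}\|u\|_{\mX_{k_1}}\|u'\|_{\mX_{k_2}}$. If $k\ne0$, at least one factor carries the time weight.

The remaining term occurs only for $k_1\ne0$, and it is supported in $r\ge(\nu/|k_1|)^{1/4}$. There, for $k\ne0$, the symbol of $k\kappa^{-1}\partial_*$ is at most
\[
|k|\rho/r\lesssim|k|\big(1+|k_1/k|^{1/4}\big)\lesssim|k_1|+|k_2| .
\]
Since $(|k_1|+|k_2|)|u||u'|\lesssim|Du||u'|+|u||Du'|$, this term obeys the same bound. So does
\[
\nu\|F\|_{L^2L^2}\le\|u\|_{L^2L^\infty}\,\nu\mS(u') .
\]
Summation over $k_1$ and $k_2$ proves the first estimate, and also $\|F_0^h\|_{L^2L^2}+\nu\|F_0\|_{L^2L^2}\lessapprox\nu^{-1/2}E^2$.

Finally, $F_0^z=-\dv\sum_ku_k^hu_{-k}^z$, and the sum has $L^2L^2$ norm $\lessapprox\nu^{-1/2}E^2$ by \eqref{emb}. The $L^2$ and $H^1$ energy estimates for \eqref{zero} now give the second estimate.
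\end{proof}

\subsection{The correction of the streak}

\begin{lemma}\label{lemV1}
Under \eqref{boot}, it holds that
\[
\|V_1\|_{L^\infty H^{1+a}}\lessapprox\nu^{-4/3}E^2,\qquad\sum_{k\ne0}\|F_k'\|_{\mY_k}\lessapprox\nu^{-3/2}E^3 .
\]
\end{lemma}

\begin{proof}
Let $\mA$ be the Stokes operator on $B$ and $\mathbb P$ the Leray projection. The difference $v_1=\bar u^h-v$ vanishes initially and solves
\[
\partial_tv_1+\nu\mA v_1=-\mathbb P(\bar u^h\cdot\nabla v_1+v_1\cdot\nabla v+\mQ),\qquad\mQ=\dv\sum_{k\ne0}u_k^h\otimes u_{-k}^h .
\]
For a test field $\varphi$ vanishing on $\partial B$, a change of variables and an integration by parts in $\theta$ give
\[
\int(u_k^h\cdot\nabla\varphi)\cdot u_{-k}^h\,dx=\int\Big((u_k^\flat\cdot\nabla\varphi)\cdot u_{-k}^h-\varphi\cdot\partial_*(u_k^\sharp u_{-k}^h)\Big),
\]
the right hand side being written in the straightened coordinates. By \eqref{point}, its modulus is at most a constant times
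\[
\big(\|\nabla\varphi\|\,\|\Theta^{1/2}u_k^\flat\|_{L^\infty}+\|\varphi\|_{L^\infty}\|\Theta^{1/2}Du_k\|\big)\|\Theta^{1/2}Du_{-k}\| .
\]
Hence \eqref{emb} yields $\|\mA^{-(1+a)/2}\mathbb P\mQ\|_{L^1L^2}\lessapprox\nu^{-1/3}E^2$. It also yields $\|\mQ\|_{L^1L^2}\lessapprox\nu^{-1}E^2$. By interpolation,
\[
\|\mA^{-1/2+a}\mathbb P\mQ\|_{L^1L^2}\lessapprox\nu^{-1/3}E^2 .
\]

For fixed $0\le l<1$ one has $\int_0^\infty\|\mA^le^{-\nu t\mA}\|\,dt\lesssim\nu^{-1}$. Moreover $\|\mA^{-1/4}\mathbb Pf\|\lesssim\|f\|_{L^{4/3}}$, and the two drift terms have $L^{4/3}$ norm $\lesssim(E+\varepsilon)\|v_1\|_{H^1}$. By \eqref{boot} they are absorbed in Duhamel's formula, and we obtain
\[
\|v_1\|_{L^1H^{1+a}}\lessapprox\nu^{-4/3}E^2 .
\]
Since $\nabla V$ is bounded in $C^{3/2}$, the right hand side of \eqref{V1} obeys the same bound in $L^1(H^{1+a}\cap H^1_0)$. The Dirichlet heat semigroup is bounded on $H^{1+a}\cap H^1_0$, and the drift is absorbed as before. This proves the first estimate.

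In the straightened coordinates,
\[
\tF_k'=-ikV_1\tu_k-\big(u_k^\flat\cdot\nabla V_1-V_1\partial_*u_k^\sharp+\partial_*(V_1u_k^\sharp)\big)e_z .
\]
It follows from \eqref{point} that
\[
\|\tF_k'^h\|+\|k\kappa^{-1}\tF_k'^z\|\lesssim\|V_1\|_{L^\infty}\|\Theta Du_k\|+\|\nabla V_1\|\,\|\Theta u_k^\flat\|_{L^\infty}.
\]
Since $\Theta\gtrsim\nu^{1/4}$, one also has $\nu\|F_k'\|\lesssim\|V_1\|_{L^\infty}\|\Theta Du_k\|+\nu\|\nabla V_1\|\,\|u_k\|_{L^\infty}$. So \eqref{emb} gives
\[
\|F_k'\|_{\mY_k}\lessapprox\nu^{-1/6}\|V_1\|_{L^\infty H^{1+a}}\|u_k\|_{\mX_k},
\]
which proves the second estimate.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Proposition \ref{prolin} and Lemmas \ref{lembil} and \ref{lemV1} show that, under \eqref{boot},
\[
E\le C\nu^{-Ma}\big(\varepsilon+\nu^{-1}E^2+\nu^{-2}E^3\big),
\]
where $M$ is absolute and $C$ depends only on $a$ and $L$. Fix $a$ so small that Proposition \ref{prolin} applies and $Ma\le\beta/4$. For small $\nu$ the last two terms are absorbed, and
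\[
E\le2C\nu^{-\beta/4}\varepsilon\le\tfrac12\nu^{1+\beta/2}.
\]
By continuity, this bound holds as long as the solution exists. It gives \eqref{main2}, and also
\[
\|u(t)\|_{H^1}\lesssim\sum_k\mS(u_k)+\|V-U\|_{H^1}+\|V_1\|_{H^1}\lesssim\nu^{-1-\beta/4}\varepsilon .
\]
In particular, the solution is global.

To obtain the decay of the average, note that
\[
(\partial_t+\bar u^h\cdot\nabla-\nu\Delta)\bar u+(\bar u^h\cdot\nabla U)e_z+\nabla\bar p=-\dv\sum_{k\ne0}u_k^h\otimes u_{-k}.
\]
By \eqref{emb}, the sum has $L^2L^2$ norm $\lessapprox\nu^{-1/2}E^2$, even with the weight $e^{c\sqrt\nu s}$. The energy estimate, first for $\bar u^h$ and then for $\bar u^z$, gives
\[
\|\bar u^h(t)\|+\nu\|\bar u^z(t)\|\lesssim\nu^{-\beta/4}\varepsilon\,e^{-c\nu t}
\]
for a small $c>0$. This proves \eqref{main1} and completes part (i).

For part (ii), take $g=(g^h(x),0)$, where $g^h\in C_c^\infty(B)$ is small, divergence free, and $x\cdot g^h\not\equiv0$. The solution is $u=(v,V-U)$, with $(v,V)$ given by \eqref{streak} and $v(0)=\nu g^h$. As functions of $\tau=\nu t$, neither $v/\nu$ nor $V$ depends on $\nu$. Since $\partial_\tau V|_{\tau=0}=2x\cdot g^h\not\equiv0$, the number $\sup_\tau\|V-U\|_{L^2}$ is positive and independent of $\nu$. \qed

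\appendix
\section{Some elementary lemmas}

In the first two lemmas, $\Lambda,\varpi,\mu$ are given by \eqref{mu} with $K\ge1$ and $\epsilon\lesssim1$. All constants are uniform in $K$, $\epsilon$ and $\zeta$.

\begin{lemma}\label{lemA1}
Let $h\in C_c^\infty(\mathbb R)$, and let $\mathsf m$ be $\mu\Lambda^l$ or $\mu\Lambda^l\varpi$. Then
\[
\|\mathsf m(hg)-h\,\mathsf mg\|\le C_h\|\mathsf m\Lambda^{-1}g\|,\qquad\|\mu(hg)\|\lesssim\|h\|_{H^3}\|\mu g\| .
\]
\end{lemma}

\begin{proof}
Since $|\mathsf m'|\le C\mathsf m/\Lambda$, one has $|\mathsf m(\eta)-\mathsf m(\eta')|\le C(1+|\eta-\eta'|)^C\mathsf m(\eta')/\Lambda(\eta')$. Also $\mu(\eta)\le(1+|\eta-\eta'|)^2\mu(\eta')$. Both estimates follow from Young's inequality.
\end{proof}

The next lemma is the reason for the two different orders in \eqref{mu}.

\begin{lemma}\label{lemA2}
Let $H_0$ be a Fourier multiplier with real symbol $\approx\Lambda^2$. There is $c>0$ such that, for $\Re\zeta\ge-c\epsilon$, $l\in\{0,-1\}$ and compactly supported $g\in H^{l+2}(\mathbb R)$,
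\[
\tn g_l\lesssim\|\mu\Lambda^l(\zeta+i\xi+\epsilon^3H_0)g\| .
\]
\end{lemma}

\begin{proof}
Let $f=(\zeta+i\xi+\epsilon^3H_0)g$, so that $\hat f=(\zeta+\epsilon^3H_0-\partial_\eta)\hat g$. With a large constant $C_1$, put
\[
\mathsf M=\mu^2\Lambda^{2l}\varpi\,\exp\Big(C_1\epsilon\int_{-\infty}^\eta\mathbf 1_{\{\epsilon\Lambda\le C_1\}}\,d\eta'\Big)\approx\mu^2\Lambda^{2l}\varpi .
\]
Integration by parts gives
\[
\Re\int\hat f\,\bar{\hat g}\,\mathsf M\,d\eta=\int\Big(\Re\zeta+\epsilon^3H_0+\frac{\mathsf M'}{2\mathsf M}\Big)|\hat g|^2\mathsf M\,d\eta .
\]
Where $\epsilon\Lambda<1$, the function $\mu^2\Lambda^{2l}\varpi$ is a multiple of $\Lambda^{2+2l+2a}$ for $\eta>0$ and of $\Lambda^{2l-2a}$ for $\eta<0$. Hence $\mathsf M'/(2\mathsf M)\ge a/\Lambda$ there. Where $1<\epsilon\Lambda\le C_1$, the exponential factor makes $\mathsf M'\ge0$. Where $\epsilon\Lambda>C_1$, one has $\mathsf M'/(2\mathsf M)\ge-\Lambda^{-1}\ge-C_1^{-3}\epsilon^3\Lambda^2$.

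Since $\varpi\ge\epsilon$, the bracket is $\gtrsim\varpi$ for small $c$. Thus $\|\mu\Lambda^l\varpi g\|\lesssim\|\mu\Lambda^lf\|$. The equation then bounds $(\zeta+i\xi)g$.
\end{proof}

\begin{lemma}\label{lemA3}
If $\Im z\le0$ and $k_*\ge0$, then $\int_0^\infty e^{-k_*y}\Ai(e^{i\pi/6}(y+z))\,dy\ne0$.
\end{lemma}

\begin{proof}
Let $A_0(z)=\int_{e^{i\pi/6}z}^\infty\Ai(t)\,dt$. Romanov \cite{Ro} proved that $A_0$ has no zeros in $\Im z\le0$ and that $\Re(A_0'/A_0)<0$ there, see also \cite{CLWZ}. Thus $|A_0(z+y)|<|A_0(z)|$ for $y>0$. Multiplied by $e^{i\pi/6}$, the integral equals
\[
A_0(z)-k_*\int_0^\infty e^{-k_*y}A_0(z+y)\,dy,
\]
which therefore cannot vanish.
\end{proof}

\section{Analysis on the streak}\label{appB}

\begin{proof}[Proof of Lemma \ref{lemX}]
\emph{Step 1. Regularity.} In the time $\tau$, the field $\mathsf v=v/\nu$ solves the planar Navier-Stokes system with unit viscosity and data of size $\delta$. The function $f=V-U$ solves
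\[
(\partial_\tau+\mathsf v\cdot\nabla-\Delta)f=2x\cdot\mathsf v,\qquad f(0)=0,\qquad f|_{\partial B}=0 .
\]
The energy estimates for $\mathsf v$ and $\partial_\tau\mathsf v$ give $\|\mathsf v\|_{H^2}+\|\partial_\tau\mathsf v\|\lesssim\delta$ for all $\tau$. The problem is invariant under rotations, so by induction the same bound holds for the first $12$ angular derivatives. These functions are therefore bounded by $C\delta$ in the parabolic H\"older space $C^{1/2,1/4}$. They vanish on $\partial B$, so the first compatibility condition holds for $f$ and its angular derivatives. The energy estimate and Schauder estimates \cite{LSU} bound $\partial_\theta^lf$ by $C\delta$ in $C^{5/2,5/4}$ for $l\le12$, uniformly in time.

Now rescale a parabolic cylinder of radius $(1-r)/2$ to unit size, truncating it at $\tau=0$, where the data belong to $C^{28}$. Apply interior estimates alternately to the vorticity equation and to the div-curl system, as in \cite{Se}, and then to the equation for $\nabla^2f$. This gives
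\[
(1-r)^l\,|\nabla^l\partial_\theta^{l'}(\mathsf v,\nabla^2f,\partial_\tau f)|\lesssim\delta\qquad(l+l'\le12).
\]
On compact subsets of $B$, the same argument bounds $20$ spatial derivatives. The field $\partial_\tau\mathsf v$ is divergence free and bounded in $L^2$, and its curl is given by the vorticity equation. Hence $16$ spatial derivatives of $\partial_\tau\mathsf v$, and then of $\partial_\tau^2f$, are bounded by $C\delta$ on compact subsets.

\emph{Step 2. The map.} Since $V$ is $C^2$ close to $U$, it has a unique critical point $x_0=O(\delta)$, which is its maximum. Put $\alpha=V(x_0)$. Taylor's formula gives
\[
1-V/\alpha=(x-x_0)\cdot\mathsf S(x)(x-x_0),\qquad\mathsf S(x)=-\frac1\alpha\int_0^1(1-\varsigma)\nabla^2V(x_0+\varsigma(x-x_0))\,d\varsigma ,
\]
and the symmetric matrix $\mathsf S$ is close to the identity. Define
\[
Y_0=\chi(4r)\,\mathsf S^{1/2}(x-x_0)+(1-\chi(4r))\,x,\qquad Y=(1-V/\alpha)^{1/2}\,\frac{Y_0}{|Y_0|}.
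\]
For $r\le1/4$ one has $Y=Y_0$, so $Y$ is regular at $x_0$. The map $Y$ is $C^1$ close to the identity and fixes $\partial B$. It is thus a diffeomorphism of $\bar B$, and $V=\alpha U\circ Y$. Let $X=Y^{-1}$.

On compact subsets of $B$, the required bounds follow from Step 1 and the chain rule. For $r\ge1/2$ one has $Y=(1-V/\alpha)^{1/2}x/r$, so $Y-x$ obeys the same bounds as $f$. There the angular derivative in the new coordinates is $\partial_\theta-(\partial_\theta f/\partial_rV)\partial_r$. Since $\partial_\theta f$ vanishes on $\partial B$, this is a combination of $\partial_\theta$ and $(1-r)\partial_r$ whose coefficients obey the weighted bounds of Step 1. These bounds therefore carry over to $X$, and the lemma is proved.
\end{proof}

\end{document}
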